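\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\mc}{\mathcal}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\RigIsoc}{\mathrm{RigIsoc}}
\newcommand{\Isoc}{\mathrm{Isoc}}
\newcommand{\Kt}{\mathrm{Kt}}
\newcommand{\Kal}{\mathrm{Kal}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\der}{\mathrm{der}}
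\newcommand{\bas}{\mathrm{bas}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}

\title{Weil cohomology theories with values in the Kaletha and Kottwitz gerbes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct two Weil cohomology theories for smooth projective varieties over $\ov{\Q}_p$, without assuming any conjecture on algebraic cycles. The first is canonical, takes values in rigid isocrystals, and realizes all of them, which answers a question of Bertoloni Meli and Dillery. The second takes values in Kottwitz's global category $\Kt_{\Q}$ and localizes to $\ell$-adic and crystalline cohomology. This proves the mixed characteristic analogue of a conjecture of Scholze.
\end{abstract}

\maketitle

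\section{Introduction}

\subsection{Motivation and overview}
Serre observed that the endomorphisms of a supersingular elliptic curve rule out a Weil cohomology theory over $\ov{\F}_p$ with coefficients in $\Q$, $\R$ or $\Q_p$. The remedy is to replace vector spaces by representations of a gerbe. Over $\Q_p$ this leads to isocrystals and crystalline cohomology. Over $\Q$ the expected target is the category $\Kt_{\Q}$ of representations of Kottwitz's global gerbe \cite{Kot14}. Scholze \cite[Conjecture 9.5]{Sch18} conjectured that varieties over $\ov{\F}_p$ have a Weil cohomology theory with values in $\Kt_{\Q}$ whose localizations are $\ell$-adic and crystalline cohomology.

What is known about this conjecture passes through abelian varieties. Langlands and Rapoport \cite{LR87} and Milne \cite{Mil03} constructed the gerbes and morphisms that should describe CM motives and their reductions, and Iakovenko \cite{Iak22} deduced Scholze's conjecture from the full Tate conjecture, under which abelian varieties generate all motives over $\ov{\F}_p$. The Tate conjecture for abelian varieties over finite fields is proved in the recent preprint \cite{OAI26}, but this says nothing about a general variety.

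A second gerbe comes from the local Langlands correspondence. For a $p$-adic field $F$, Kaletha \cite{Kal16} introduced a gerbe $\mc{E}_{\Kal}$ which, unlike the isocrystal gerbe, accounts for every inner form of every connected reductive group. Fargues \cite{Far22} related it to roots of Lubin--Tate isocrystals, and Bertoloni Meli and Dillery \cite{BMD26} described its category of representations $\RigIsoc_F$ explicitly. They asked whether this category refines the geometrization of the local Langlands correspondence, for which see \cite{DE26}, and whether some natural cohomology theory takes values in it.

In this paper we construct cohomology theories with values in both categories, for all smooth projective varieties over $\ov{\Q}_p$. They are tensor functors on Andr\'e's category $\Mot$ of motives over $\ov{\Q}_p$ \cite{And96}, so they have K\"unneth isomorphisms, Poincar\'e duality, cycle classes, the hard Lefschetz theorem and the usual Betti numbers. For a motive $M$ we write $G_M$ for the identity component of its motivic Galois group and $D_F(M) \in \Isoc_F$ for the isocrystal that $p$-adic Hodge theory attaches to it (see \S\ref{sec:D}). When $F=\Q_p$ this is Hyodo--Kato cohomology, and hence the crystalline cohomology of the special fiber in the case of good reduction.

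\begin{thm}\label{thm:rig}
For every finite extension $F/\Q_p$ there is a canonical Weil cohomology theory $H_{\Kal} \colon \Mot \to \RigIsoc_F$ with the following properties.
\begin{enumerate}
\item Every object of $\RigIsoc_F$ is a direct summand of $H^*_{\Kal}(A)$ for some abelian variety $A$.
\item If $G_M$ is semisimple, then $H_{\Kal}(M)$ is the image of $D_F(M)$ under the functor $\Isoc_F \to \RigIsoc_F$.
\item If $G_M$ is a torus, then $H_{\Kal}(M)$ is constant.
\item Let $F=\Q_p$ and let $A$ be an abelian variety with good reduction $A_0$. The action of $\End^0(A)$ on $H^1_{\Kal}(A)$ extends to the centralizer in $\End^0(A_0)$ of the center of $\End^0(A)$.
\end{enumerate}
Conversely, if a Tannakian category $\mc{T}$ over $\Q_p$ receives a tensor functor from $\Mot$ satisfying \textnormal{(3)} and \textnormal{(4)}, then it receives a tensor functor from every finitely generated Tannakian subcategory of $\RigIsoc_{\Q_p}$.
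\end{thm}

The last assertion is a version of Serre's argument, and it shows that Kaletha's gerbe is forced by the geometry of abelian varieties. Our second result is global.

\begin{thm}\label{thm:kt}
There is a Weil cohomology theory $H_{\Kt} \colon \Mot \to \Kt_{\Q}$ with the following properties. On the tensor subcategory generated by any finite set of smooth projective varieties over $\ov{\Q}_p$,
\begin{itemize}
\item its localization at each $\ell \neq p$ is isomorphic, as a tensor functor, to $\ell$-adic cohomology;
\item its localization at $p$ is isomorphic, as a tensor functor, to Hyodo--Kato cohomology;
\item its localization at $\infty$ places $H^i$ in degree $i$.
\end{itemize}
\end{thm}

For varieties with good reduction, these are the localizations that Scholze predicts for the special fiber. The conjecture also predicts the isomorphism class of the global object: it should be the one attached by Langlands and Rapoport to the eigenvalues of Frobenius. We prove this whenever the conjugacy class of Frobenius in $G_X$ is independent of $\ell$, including $\ell=p$. We then call $X$ \emph{Frobenius compatible} (Definition \ref{def:compatible}).

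\begin{thm}\label{thm:frob}
The theory $H_{\Kt}$ can be chosen so that, for every Frobenius compatible $X$, the object $H^i_{\Kt}(X)$ is the one attached to the Frobenius eigenvalues of the special fiber. This applies to every $X$ with good reduction whose powers satisfy the Hodge conjecture.
\end{thm}

We do not prove Scholze's conjecture itself. Our theories are functorial for algebraic cycles in characteristic zero, and say nothing about varieties or cycles over $\ov{\F}_p$ that do not lift. Moreover $H_{\Kt}$, unlike $H_{\Kal}$, depends on choices, and outside the setting of Theorem \ref{thm:frob} we do not show that $H^i_{\Kt}(X)$ depends only on the special fiber.

Both constructions separate the center of the motivic Galois group from its derived group. The center assigns to each motive a fractional CM type, made up of average Hodge--Tate weights. It cannot be divided out within $\Isoc_F$, but it can be within $\RigIsoc_F$, and the result is $H_{\Kal}$. This is modeled on Fargues' description of $\mc{E}_{\Kal}$ and on the normalization of vector bundles in the theorem of Narasimhan and Seshadri. For $H_{\Kt}$ we treat the center once and for all using a universal torus, as in \cite[Satz 2.3]{LR87}, and then pass to a cover of the kind used by Milne and Shih \cite[\S 3]{MS82}, on which the infinitely many simple factors become independent of each other. Each factor presents an obstruction similar to the Kottwitz invariant of a point on a Shimura variety. Because motives are polarized, this obstruction can always be absorbed at the real place. The use of tori with prescribed localizations follows \cite{LR87} and \cite{KMS22}. For quadratic forms, a related comparison of the Betti and crystalline realizations appears in \cite{AM22}.

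\subsection{Preliminary notation}
We use the following conventions.
\begin{itemize}
\item We fix $\ov{\Q} \subset \ov{\Q}_p$ and an isomorphism $\ov{\Q}_p \cong \C$, and write $C$ for the completion of $\ov{\Q}_p$. We also fix a place of $\ov{\Q}$ above each $\ell \neq p$.
\item $F \subset \ov{\Q}_p=\ov{F}$ is a finite extension of $\Q_p$. The absolute Galois group of a field $K$ is $\Gamma_K$, and $\Gamma_v = \Gamma_{\Q_v}$.
\item $\mc{C}(\Gamma_F, A)$ is the group of locally constant functions with values in $A$, with action $(\gamma a)(\sigma) = a(\gamma^{-1}\sigma)$. The average of $a \in \mc{C}(\Gamma_F,\Q)$ is $\int a$.
\item $\D$, $\tilde{t}$ and $u$ are the $F$-groups of multiplicative type with character groups $\Q$, $\mc{C}(\Gamma_F,\Q)$ and $\mc{C}(\Gamma_F,\Q/\Z)$. The band of $\RigIsoc_F$ is $u$.
\item Tensor functors are linear and exact. An object is \emph{constant} if it is a sum of unit objects.
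\item For $G$ connected reductive, $\pi_1(G)$ is its algebraic fundamental group and $G \git G$ is its variety of semisimple conjugacy classes.
\end{itemize}

\tableofcontents

\section{Construction of Cohomology Theories}

\subsection{Motives}\label{sec:mot}
The category $\Mot$ of motives over $\ov{\Q}_p$ defined by motivated cycles is Tannakian over $\Q$, semisimple and polarized, and Betti and $\ell$-adic cohomology are fiber functors on it \cite[\S 4]{And96}. Let $\bG$ be the identity component of its Tannakian group for the Betti realization. It is the inverse limit of the connected reductive groups $G_M$. Any tensor functor on $\Rep(\bG)$ restricts to one on $\Mot$, and this is how we obtain our cohomology theories. Let $G$ be an algebraic quotient of $\bG$. It carries the following structures.

First, there is a central weight cocharacter $w$, acting on $H^i$ by $z^i$. The Hodge structure gives a homomorphism $h \colon \Res_{\C/\R}\Gm \to G_{\R}$, and since polarizations are motivated, conjugation by $h(\sqrt{-1})$ is a Cartan involution of $(G/w(\Gm))_{\R}$ \cite[Lemme 2.8]{Del72}. It follows that
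\begin{equation}\label{eq:real}
G^{\ad}_{\R} \text{ has a compact maximal torus, and the center of } (G/w(\Gm))_{\R} \text{ is compact.}
\end{equation}

Second, every variety and every motivated cycle is defined over a finite extension of $\Q_p$. So for each prime $\ell$ and each large enough finite extension $K/\Q_p$ we have a representation $\rho_\ell \colon \Gamma_K \to G(\Q_\ell)$. The representation $\rho_p$ is potentially semistable \cite{Tsu99}, and its Hodge--Tate decomposition defines a cocharacter $\mu$ of $G_C$. We normalize $\mu$ to have weight $j$ on $H^{i-j}(X,\Omega^j)(-j)$, and write $[\mu] \in \pi_1(G)$ for its class. All of these structures are compatible as $G$ varies.

\subsection{Modifications}\label{sec:D}
Let $X_F$ be the Fargues--Fontaine curve attached to $F$ and $C^\flat$, with its point $\infty$. For $V \in \Rep(G_F)$, let $\mc{V}_F(V)$ be the modification of $V \otimes_F \mc{O}_{X_F}$ at $\infty$ given by the lattice
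\begin{equation*}
(V \otimes_F B_{\dR})^{\Gamma_K} \otimes_K B_{\dR}^+ \subset V \otimes_F B_{\dR},
\end{equation*}
for any large $K$. The Harder--Narasimhan filtration is compatible with tensor products. Moreover, $\Isoc_F$ is tensor equivalent to the category of $\Q$-graded bundles whose piece of degree $\lambda$ is semistable of slope $-\lambda$ (\cite[Th\'eor\`eme 8.2.10]{FF18}, \cite[\S 3]{Ans19}). Taking the graded pieces of $\mc{V}_F(V)$ therefore defines a tensor functor
\begin{equation*}
D_F \colon \Rep(\bG_F) \to \Isoc_F,
\end{equation*}
which is exact because its source is semisimple. By \cite[Chapitre 10]{FF18}, $D_{\Q_p}$ is Fontaine's functor $D_{\mathrm{st}}$, with scalars extended to $W(\ov{\F}_p)[1/p]$ and the monodromy operator forgotten. On $\Mot$ it is thus Hyodo--Kato cohomology.

Write $b_p(G) \in B(\Q_p,G)$ for the class of $D_{\Q_p}$ on $\Rep(G_{\Q_p})$. We normalize the Kottwitz map $\kappa$ so that it is the slope on $B(\Q_p,\Gm)$. The Kottwitz invariant of a modification of the trivial $G$-bundle is given by the type of the modification \cite[Proposition 3.5.3]{CS17}. With our signs, which can be checked on $\Q_p(-1)$, this says that
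\begin{equation}\label{eq:kappa}
\kappa(b_p(G)) = [\mu] \quad \text{in } \pi_1(G)_{\Gamma_p}.
\end{equation}

Now let $Z$ be the connected center of $G$. Since $X_*(Z)_{\Q} = \pi_1(G)_{\Q}$, the class $[\mu]$ gives a rational cocharacter $\mu_Z$ of $Z$.

\begin{defn}
The \emph{type} of $\chi \in X^*(Z)$ is the function $t_\chi \in \mc{C}(\Gamma_F,\Q)$ given by $t_\chi(\sigma) = \langle \sigma^{-1}\chi, \mu_Z \rangle$.
\end{defn}

The map $\chi \mapsto t_\chi$ is additive, $\Gamma_F$-equivariant, and compatible with enlarging $G$. The torus $Z_F$ acts on every $V \in \Rep(G_F)$ by automorphisms, and hence acts on $D_F(V)$. Write $V_\chi$ for the $\chi$-eigenspace of $V_{\ov{F}}$.

\begin{lem}\label{lem:type}
Suppose that $V_\chi \neq 0$.
\begin{enumerate}
\item The number $t_\chi(\sigma)$ is the average weight of $\mu$ on $V_{\sigma^{-1}\chi} \otimes_{\ov{F}} C$.
\item If $G$ is a torus, then $t_\chi$ takes values in $\Z$ and the $\chi$-part of $D_F(V)$ has the single slope $\int t_\chi$.
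\end{enumerate}
\end{lem}

\begin{proof}
If $n = \dim V_\chi$, then $\det V_{\sigma^{-1}\chi}$ is a character of $G$ that restricts to $n\sigma^{-1}\chi$ on $Z$. Pairing it with $\mu$ gives (1). In (2) we have $\mu_Z=\mu$, so $t_\chi$ is integral. Let $E/F$ be a finite Galois extension splitting $G$. The points of $X_E$ above $\infty$ are indexed by $\Gamma_{E/F}$, and the $\chi$-part of the pullback of $\mc{V}_F(V)$ to $X_E$ is a sum of copies of $\mc{O}(-\sum_\sigma \langle \sigma\chi,\mu\rangle \infty_\sigma)$. This line bundle has degree $-[E:F]\int t_\chi$, and pullback to $X_E$ multiplies slopes by $[E:F]$.
\end{proof}

\subsection{The theory $H_{\Kal}$}
In \cite[\S\S 2.5--2.7]{BMD26}, the category $\RigIsoc_F$ is defined as the direct limit of categories $R\mc{I}_{E/F,s}$ banded by $\Res_{E/F}\mu_s$, each of which is a quotient of a category $\mc{I}_{E/F,s}$. Let $\mc{I}_F$ be the direct limit of the latter. The quotient functors give a tensor functor
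\begin{equation*}
q \colon \mc{I}_F \to \RigIsoc_F
\end{equation*}
which is the inclusion $u \subset \tilde{t}$ on bands. In other words, $q$ reduces degrees modulo $\mc{C}(\Gamma_F,\Z)$. This is the only property of $q$ that we use.

\begin{lem}\label{lem:I}
The category $\mc{I}_F$ is the category of isocrystals with an action of $\tilde{t}$ such that the part of degree $a \in \mc{C}(\Gamma_F,\Q)$ has the single slope $-\int a$.
\end{lem}

\begin{proof}
Let $L$ and $L_E$ be the completed maximal unramified extensions of $F$ and $E$. An object of $\mc{I}_{E/F,s}$ is an $L_E$-vector space with a semilinear action of $W_{L_E/F}$ and a compatible grading by functions $a \colon \Gamma_{E/F} \to \frac{1}{s}\Z$. By descent along $L_E/L$, this is an isocrystal over $F$ with an action of the corresponding quotient of $\tilde{t}$. There is one further condition: the part of degree $a$ has a basis on which the $s$th power of the Frobenius of $E$ acts by a certain element of $E$ of normalized valuation $-s\sum_\sigma a(\sigma)$. By the Dieudonn\'e--Manin theorem, this holds exactly when that part has slope $-\sum_\sigma a(\sigma)$ relative to $E$, which is slope $-\int a$ relative to $F$. Finally, the transition functors inflate $a$.
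\end{proof}

The actions of $Z_F$ and of the slope torus $\D$ on $D_F(V)$ commute. We let $\tilde{t}$ act on $D_F(V)$ through the homomorphism $\tilde{t} \to Z_F \times \D$ given on characters by
\begin{equation}\label{eq:degree}
(\chi,\lambda) \longmapsto a_{\chi,\lambda} := \Big(\int t_\chi\Big) - t_\chi - \lambda .
\end{equation}
Since $\int a_{\chi,\lambda} = -\lambda$, Lemma \ref{lem:I} shows that we obtain an object $\wt{D}_F(V)$ of $\mc{I}_F$. The action is functorial in $V$, compatible with tensor products, and unchanged when $G$ is enlarged. So $\wt{D}_F$ is a tensor functor on $\Rep(\bG_F)$.

\begin{defn}
For a motive $M$ with $p$-adic \'etale realization $H_p(M)$, we set
\begin{equation*}
H_{\Kal}(M) = q\big(\wt{D}_F(H_p(M) \otimes_{\Q_p} F)\big).
\end{equation*}
\end{defn}

The group $\bG_{\Q_p}$ can be defined using $H_p$ in place of the Betti realization. Hence $H_{\Kal}$ involves no choices beyond those made in defining $\RigIsoc_F$.

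\subsection{Kottwitz sets}\label{sec:kottwitz}
We turn to the global theory. Let $k$ be $\Q$ or one of its completions. For a linear algebraic group $G$ over $k$, the set $B(k,G)$ classifies $G$-torsors on the Kottwitz gerbe, or equivalently tensor functors $\Rep(G) \to \Kt_k$ \cite[\S 6]{Iak22}. We use the same letter for a class and a cocycle representing it, and write $J_b$ for the automorphism group of $b$. For finite $v$ the category $\Kt_{\Q_v}$ is $\Isoc_{\Q_v}$, and $\Q_\ell$-vector spaces are viewed as its constant objects. The objects of $\Kt_{\R}$ are $\Z$-graded. We fix the sign of this grading so that the rank one object of $\Kt_\Q$ with slope $1$ at $p$ and slope $0$ at the other primes has degree $2$.

We will use the following results of Kottwitz, in which $G$ is connected reductive.
\begin{enumerate}
\item[(K1)] A family in $\bigoplus_v B(\Q_v,G)_{\bas}$ comes from $B(\Q,G)_{\bas}$ if and only if its Kottwitz invariants sum to zero in $\pi_1(G)_{\Gamma_\Q}$ \cite[\S 1.4 and Proposition 15.6]{Kot14}.
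\item[(K2)] For a torus $T$, the map $\kappa \colon B(\Q_v,T) \to X_*(T)_{\Gamma_v}$ is bijective at every place \cite[\S\S 1.1, 1.5]{Kot14}. A locally trivial class in $B(\Q,T)$ has trivial Newton point and so lies in $H^1(\Q,T)$. Thus a class for an induced torus is determined by its localizations.
\item[(K3)] If $G' \to G$ is surjective and its kernel is a central torus, then $B(k,G')_{\bas} \to B(k,G)_{\bas}$ is surjective \cite[\S 1.3]{Kot14}.
\item[(K4)] For finite $v$, a class in $B(\Q_v,G)$ is determined by its Newton point and Kottwitz invariant \cite[\S 4.13]{Kot97}, hence by its Kottwitz invariant and its image in $B(\Q_v,G^{\ad})$. If $G$ is quasi-split, every class comes from a maximal torus \cite[Propositions 5.3 and 6.2]{Kot85}.
\end{enumerate}
We also use twisting. If $c \in B(\Q,G)$ is basic, then $b \mapsto bc$ is a bijection $B(k,J_c) \to B(k,G)$. It commutes with localization, preserves automorphism groups and basic classes, and translates Kottwitz invariants and images in $B(k,G^{\ab})$ by those of $c$.

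\subsection{Adjoint groups}
In this subsection $H$ is an adjoint group over $\Q$ such that $H_\R$ has a compact maximal torus. We are given an extension $G' \to H$ by a central torus $Z'$, such that $G'_{\der}$ is simply connected and $D := G'^{\ab}$ is an induced torus. There is then an exact sequence
\begin{equation}\label{eq:pi1}
0 \to X_*(Z') \to X_*(D) = \pi_1(G') \to \pi_1(H) \to 0 .
\end{equation}
Let $G^* \to H^*$ be the quasi-split inner form of $G' \to H$. The group $H^*_\R$ also has a compact maximal torus. The next lemma is where the global obstruction is absorbed at the real place.

\begin{lem}\label{lem:absorb}
Let $\ov{I} \subset H^*$ be a connected reductive subgroup such that $\ov{I}_\R$ contains a compact maximal torus of $H^*_\R$, and let $I \subset G^*$ be its preimage. Suppose we are given $d^* \in B(\Q,D)$ and, for each finite $v$, a class $\ov{\beta}_v \in B(\Q_v,\ov{I})_{\bas}$. Assume that almost all $\ov{\beta}_v$ are trivial, and that $\kappa(\ov{\beta}_v)$ and $\kappa(d^*_v)$ have the same image in $\pi_1(H)_{\Gamma_v}$. Then there is $\beta \in B(\Q,I)_{\bas}$ which maps to $d^*$ and to every $\ov{\beta}_v$, and whose image in $B(\R,G^*)$ is basic.
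\end{lem}

\begin{proof}
For finite $v$, lift $\ov{\beta}_v$ to $\beta_v \in B(\Q_v,I)_{\bas}$ using (K3). By \eqref{eq:pi1} and (K2), the image of $\beta_v$ in $B(\Q_v,D)$ differs from $d^*_v$ by a class coming from $B(\Q_v,Z')$. After translating $\beta_v$ by such a class we may assume that it maps to $d^*_v$. When $\ov{\beta}_v$ and $d^*_v$ are both trivial, which happens for almost all $v$, we take $\beta_v$ to be trivial.

Let $S \subset I_\R$ be the preimage of a compact maximal torus. The maps
\begin{equation*}
X_*(S) \to \pi_1(I) \to X_*(D)
\end{equation*}
are both surjective. Choose $\lambda \in X_*(S)$ lifting $\kappa(d^*_\infty)$, and set
\begin{equation*}
\varepsilon = [\lambda] + \sum_{v < \infty} \kappa(\beta_v) \in \pi_1(I)_{\Gamma_\Q}.
\end{equation*}
As $d^*$ is global, $\varepsilon$ maps to zero in $X_*(D)_{\Gamma_\Q}$. Taking coinvariants is right exact, so $\varepsilon$ is the class of some $\lambda'$ in the kernel of $X_*(S) \to X_*(D)$.

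Let $\beta_\infty \in B(\R,I)$ be the image of the class in $B(\R,S)$ with invariant $\lambda - \lambda'$. Its Newton point is a cocharacter of $S$ defined over $\R$. Since $S$ is compact modulo $Z'$, this cocharacter is central in $G^*$. So all the $\beta_v$ are basic and their invariants sum to zero, and (K1) provides $\beta$. The image of $\beta$ in $B(\Q,D)$ has the same localizations as $d^*$, and equals $d^*$ by (K2).
\end{proof}

Part (2) of the following proposition is needed only for Theorem \ref{thm:frob}.

\begin{prop}\label{prop:adjoint}
Let $d \in B(\Q,D)$ and $b_p \in B(\Q_p,H)$, and put $b_\ell = 1$ for $\ell \neq p$. Assume that $\kappa(d_v)$ maps to $\kappa(b_v)$ for all finite $v$.
\begin{enumerate}
\item There is a lift $b' \in B(\Q,G')$ of $d$ whose image $b \in B(\Q,H)$ localizes to $b_v$ at every finite $v$ and is basic at $\infty$.
\item Suppose we are also given semisimple elements $\gamma_v \in J_{b_v}(\Q_v)$, for all finite $v$, which define one and the same point of $(H \git H)(\Q)$. Assume that their adjoint eigenvalues have absolute value $1$ under every complex embedding, and that the Newton point of $b_p$ factors through the Zariski closure of $\gamma_p^{\Z}$. Then $b'$ can be chosen so that, for some $m \geq 1$ and some $\gamma \in J_b(\Q)$, the localization of $(b,\gamma)$ at $p$ is isomorphic to $(b_p,\gamma_p^m)$.
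\end{enumerate}
\end{prop}

\begin{proof}
Let $\ov{c} \in H^1(\Q,H^*)$ define the inner form $H$. By (K3) it lifts to a basic class $c \in B(\Q,G^*)$, and $G' = J_c$. Put $b_v^* = b_v \ov{c}_v \in B(\Q_v,H^*)$ and $d^* = d \cdot c^{\ab}$. Then $\kappa(d^*_v)$ maps to $\kappa(b_v^*)$, and $b^*_v$ is trivial outside a finite set of primes $\Sigma$ containing $p$.

It suffices to find $\ov{I}$ as in Lemma \ref{lem:absorb} and, for $v \in \Sigma$, classes $\ov{\beta}_v \in B(\Q_v,\ov{I})_{\bas}$ mapping to $b_v^*$. Indeed, we may then take $\ov{\beta}_v$ trivial for $v \notin \Sigma$, apply the lemma, and define $b'$ by requiring $b'c$ to be the image of $\beta$ in $B(\Q,G^*)$.

For (1), by (K4) each $b_v^*$ with $v \in \Sigma$ comes from a maximal torus $T_v \subset H^*_{\Q_v}$. Let $T_\infty$ be a compact maximal torus of $H^*_\R$. By weak approximation for the variety of maximal tori \cite[\S 7.1]{PR94}, some maximal torus of $H^*$ is $H^*(\Q_v)$-conjugate to $T_v$ for every $v \in \Sigma \cup \{\infty\}$. We take $\ov{I}$ to be this torus.

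For (2), let $m$ be a multiple of the order of the center of the simply connected cover of $H$. The class of $\gamma_v^m$ then lifts canonically to a rational semisimple class of that cover. By the theorem of Steinberg and Kottwitz \cite[\S 4]{Kot82}, the class of $\gamma_v^m$ therefore contains an element $\gamma_0 \in H^*(\Q)$. After increasing $m$, the Zariski closure of $\gamma_0^{\Z}$ is a torus $S_0$. We take for $\ov{I}$ the centralizer of $S_0$, which is connected and reductive. The assumption on eigenvalues makes $S_0(\R)$ compact, so it lies in a maximal torus of a maximal compact subgroup of $H^*(\R)$. That torus is maximal in $H^*_\R$, because $H^*_\R$ has a compact maximal torus, and it is contained in $\ov{I}_\R$.

For $v \in \Sigma$, view $\gamma_v^m$ as an automorphism of $b_v^*$, and conjugate the cocycle $b_v^*$ so that this automorphism becomes $\gamma_0$. As $\gamma_0$ is rational, the cocycle now takes values in $\ov{I}$ and defines a class $\ov{\beta}_v$. Its Newton point is trivial if $v \neq p$ and factors through $S_0$ if $v=p$, so it is basic. Finally, $\gamma_0$ is central in $\ov{I}$, so it is an automorphism of the image of $\beta$ in $B(\Q,H^*)$. It gives the required $\gamma$.
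\end{proof}

\subsection{The theory $H_{\Kt}$}\label{sec:HKt}
We now assemble the simple factors of $\bG$, starting with a universal torus. For a finite Galois extension $E/\Q$ put $T_E = \Res_{E/\Q}\Gm$, so that $X_*(T_E) = \Z[\Gamma_{E/\Q}]$. Let $T$ be the inverse limit of the $T_E$ under the norm maps. By (K1) and (K2), there is a unique $d_E \in B(\Q,T_E)$ with invariant $1$ at $p$, invariant $-1$ at $\infty$, and invariant $0$ elsewhere. By uniqueness these classes are compatible with norms. Choosing torsors and isomorphisms along a cofinal sequence of fields $E$, we obtain a $T$-torsor $P_T$ on the Kottwitz gerbe whose pushout $P_{T_E}$ to $T_E$ has class $d_E$.

Let $(H_j)_{j \in J}$ be the $\Q$-simple adjoint quotients of $\bG$. Fix $j$, and choose $E=E_j$ such that $\Gamma_E$ acts trivially on $\pi_1(H_j)$. Recall that central isogenies onto a connected reductive group, with connected source, correspond to Galois-stable subgroups of finite index in its fundamental group. Let
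\begin{equation*}
G_j \to H_j \times T_E
\end{equation*}
be the isogeny corresponding to the graph of the map $\Z[\Gamma_{E/\Q}] \to \pi_1(H_j)$, $x \mapsto x[\mu]$. Then $\pi_1(G_j) = X_*(T_E)$. So $G_j$ has simply connected derived group, and $G_j^{\ab} = T_E$.

\begin{lem}\label{lem:factor}
There is a lift $b_j \in B(\Q,G_j)$ of $d_E$ whose image in $B(\Q,H_j)$ is trivial at every $\ell \neq p$, equal to $b_p(H_j)$ at $p$, and basic at $\infty$.
\end{lem}

\begin{proof}
Choose generators $m_1 = [\mu], m_2, \dots, m_r$ of $\pi_1(H_j)$. Let $G' \to H_j \times T_E^r$ be the isogeny corresponding to the graph of $(x_i) \mapsto \sum x_i m_i$. As before, $G'_{\der}$ is simply connected and $G'^{\ab} = T_E^r$. The center of $G'$ is a torus, because $\pi_1(G') \to \pi_1(H_j)$ is surjective. The group $G_j$ is the kernel of the map from $G'$ to the last $r-1$ factors of $T_E^r$.

By \eqref{eq:real} and \eqref{eq:kappa}, Proposition \ref{prop:adjoint} applies to $d = (d_E,1,\dots,1)$ and $b_p(H_j)$. The resulting $G'$-torsor has trivial pushout to $T_E^{r-1}$, so it reduces to a $G_j$-torsor. This torsor has the required pushouts to $T_E$ and $H_j$.
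\end{proof}

Choose a torsor $P_j$ in the class $b_j$ together with an equivariant map $P_j \to P_{T_{E_j}}$. Define
\begin{equation*}
\wt{\bG} = \Big\{ (t,(g_j)) \in T \times \prod_{j \in J} G_j \ : \ t \text{ and } g_j \text{ have the same image in } T_{E_j} \text{ for all } j \Big\},
\end{equation*}
and define $P \subset P_T \times \prod_j P_j$ by the same conditions. Since each $G_j \to T_{E_j}$ is faithfully flat, $P$ is an inverse limit of torsors with faithfully flat affine transition maps. It is therefore a $\wt{\bG}$-torsor for the fpqc topology. Note that no compatibility is required among the choices made for different $j$.

\begin{lem}\label{lem:theta}
There is a homomorphism $\theta \colon \wt{\bG} \to \bG$ which commutes with the projections to the $H_j$ and, for every algebraic quotient $G$ of $\bG$, induces $x \mapsto x[\mu]$ on fundamental groups.
\end{lem}

\begin{proof}
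Write $G^{\ad} = \prod_{j \in J_G} H_j$. Choose a finite Galois extension $E$ which contains $E_j$ for all $j \in J_G$ and such that $\Gamma_E$ acts trivially on $\pi_1(G)$. The image $\wt{G}$ of $\wt{\bG}$ in $T_E \times \prod_{j \in J_G} G_j$ is an extension of $T_E$ by the simply connected cover of $G^{\ad}$. So it is connected reductive, and $\pi_1(\wt{G}) = \Z[\Gamma_{E/\Q}]$.

The map $x \mapsto x[\mu]$ defines a homomorphism $T_E \to G^{\ab}$, and hence a homomorphism $\wt{G} \to G^{\ad} \times G^{\ab}$. By the definition of the $G_j$, the induced map on fundamental groups is the composite
\begin{equation*}
\Z[\Gamma_{E/\Q}] \xrightarrow{\ x \mapsto x[\mu]\ } \pi_1(G) \hookrightarrow \pi_1(G^{\ad} \times G^{\ab}).
\end{equation*}
So this homomorphism lifts through the central isogeny $G \to G^{\ad} \times G^{\ab}$. The lift is unique because $\wt{G}$ is connected. It is therefore defined over $\Q$ and compatible with enlarging $E$ and $G$.
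\end{proof}

\begin{defn}
The theory $H_{\Kt}$ is the composite
\begin{equation*}
\Mot \to \Rep(\bG) \xrightarrow{\ \theta^*\ } \Rep(\wt{\bG}) \xrightarrow{\ P\ } \Kt_{\Q}.
\end{equation*}
\end{defn}

\begin{proof}[Proof of Theorem \ref{thm:kt}]
Let $M$ be the sum of the motives of the given varieties and of $\mathbb{P}^1$, and put $G = G_M$. On the subcategory generated by $M$, the functor $H_{\Kt}$ is given by the class $b \in B(\Q,G)$ of the pushout of $P$.

By Lemma \ref{lem:theta} and the definition of $d_E$, the Kottwitz invariant of $b$ is $0$ at $\ell \neq p$ and $[\mu]$ at $p$. By Lemma \ref{lem:factor}, the image of $b$ in $B(\Q_v,G^{\ad})$ is trivial at $\ell \neq p$ and equal to $b_p(G^{\ad})$ at $p$. Now (K4) and \eqref{eq:kappa} show that $b$ is trivial at $\ell \neq p$ and equal to $b_p(G)$ at $p$. The trivial class corresponds to Betti cohomology with coefficients in $\Q_\ell$, which is $\ell$-adic cohomology. This proves the first two assertions.

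At $\infty$ the class $b$ is basic, so its Newton point is central and defined over $\R$. By \eqref{eq:real} it is a rational multiple of $w$. The object $H^2_{\Kt}(\mathbb{P}^1)$ has slope $1$ at $p$ and slope $0$ at the other primes, so it has degree $2$. Hence $H^i$ has degree $i$.
\end{proof}

\section{The structure of $H_{\Kal}$ and $H_{\Kt}$}

In this section we prove Theorems \ref{thm:rig} and \ref{thm:frob}.

\subsection{Comparison with isocrystals}

\begin{proof}[Proof of Theorem \ref{thm:rig}(2)--(4)]
If $G_M$ is semisimple then $Z$ is trivial, and \eqref{eq:degree} gives the part of slope $\lambda$ the constant degree $-\lambda$. This grading, followed by $q$, is the functor $\Isoc_F \to \RigIsoc_F$ of \cite[\S 3.2]{BMD26}. This proves (2).

If $G_M$ is a torus, then by Lemma \ref{lem:type}(2) every degree that occurs has the form $-t_\chi$ and lies in $\mc{C}(\Gamma_F,\Z)$. So $u$ acts trivially on $H_{\Kal}(M)$, which is then constant by Galois descent. This proves (3).

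For (4), take $M = h^1(A)$. The group $G_M$ contains the Mumford--Tate group of $A$ and commutes with $\End^0(A)$. Its center $Z$ therefore acts by endomorphisms of the Hodge structure which commute with $\End^0(A)$, that is, through the center of $\End^0(A)$. The centralizer of this center in $\End^0(A_0)$ acts on $D_{\Q_p}(M) = H^1_{\cris}(A_0)$ and commutes with both $Z$ and $\D$. Hence it acts on $\wt{D}_{\Q_p}(M)$ and on $H^1_{\Kal}(A)$.
\end{proof}

\subsection{Realization of simple objects}\label{sec:simple}
We recall a standard construction. Let $K$ be a CM field and $n \geq 3$. For each embedding $\varphi \colon K \to \ov{\Q}_p$ let $r_\varphi \geq 0$ be an integer, with $r_\varphi + r_{\ov{\varphi}} = n$ for all $\varphi$ and $0 < r_\varphi < n$ for some $\varphi$. Consider polarized abelian varieties $A$ with an action of $K$ up to isogeny, such that the $\varphi$-eigenspace of $H^0(A,\Omega^1)$ has dimension $r_\varphi$. They are parametrized by nonempty unitary Shimura varieties. The derived group of such a Shimura variety is the restriction of scalars of a special unitary group in $n$ variables, which is almost $\Q$-simple and not compact. Outside a countable union of proper closed subvarieties, the Mumford--Tate group of $A$ contains this derived group. We call such an $A$ \emph{generic}. For generic $A$, each $K$-eigenspace in $H^1(A)$ is an irreducible representation of the Mumford--Tate group, and $\End^0(A)=K$.

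\begin{proof}[Proof of Theorem \ref{thm:rig}(1)]
Let $\mc{S} \subset \mc{C}(\Gamma_F,\Q/\Z)$ be the set of characters of $u$ that occur in $H^*_{\Kal}(A)$ for some abelian variety $A$. It is stable under $\Gamma_F$, and closed under addition by the K\"unneth formula. As $\mc{C}(\Gamma_F,\Q/\Z)$ is a torsion group, $\mc{S}$ is a subgroup. The category $\RigIsoc_F$ is semisimple, and a simple object is determined by any one of the characters that occur in it (cf.\ \cite[Theorem 1.2]{BMD26}). Sums of simple objects are then obtained from products of abelian varieties. So it suffices to prove that $\mc{S}$ is the whole group.

We first show that every nonzero $a \in \mc{C}(\Gamma_F,\Q/\Z)$ lies in $\mc{S}$ up to a constant function. Suppose that $a$ factors through $\Gamma_{E/F}$ and that $na=0$, with $n \geq 3$. Choose a totally real field $K^+$ with a dense embedding into $E$, and an imaginary quadratic field $K_0$ in which $p$ splits. Put $K = K^+K_0$ and extend the embedding to $\tau \colon K \to E$. The embeddings $\sigma\tau$, for $\sigma \in \Gamma_{E/F}$, are distinct. They all agree on $K_0$, so no two of them are complex conjugate. We can therefore choose a signature $(r_\varphi)$ with
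\begin{equation*}
r_{\sigma^{-1}\tau}/n \equiv -a(\sigma) \pmod{\Z}.
\end{equation*}
Since $a \neq 0$, some $r_\varphi$ lies strictly between $0$ and $n$.

Let $A$ be generic of this signature and put $G = G_{h^1(A)}$. This group commutes with $K$ and contains the Mumford--Tate group, so it acts irreducibly on the $\tau$-eigenspace of $H^1(A,\ov{F})$. Hence $Z$ acts on that eigenspace by a character $\chi$, and on the $\sigma^{-1}\tau$-eigenspace by $\sigma^{-1}\chi$. The Hodge--Tate decomposition is $K$-equivariant, so the average weight of $\mu$ on the latter eigenspace is $r_{\sigma^{-1}\tau}/n$. Taking its determinant, as in Lemma \ref{lem:type}(1), we find $t_\chi(\sigma) = r_{\sigma^{-1}\tau}/n$. If $\lambda$ is any slope of the $\chi$-part of $D_F(h^1(A))$, then $a_{\chi,\lambda}$ is congruent to $a + (\int t_\chi - \lambda)$, as desired.

It follows that $(\gamma-1)a \in \mc{S}$ for all $\gamma \in \Gamma_F$ and all $a$. It remains to see that these elements generate $\mc{C}(\Gamma_F,\Q/\Z)$. Given $a$, $E$ and $n$ as above, choose a finite Galois extension $E'/F$ containing $E$ with $n \mid [E':E]$. As observed in \cite[Remark 2.12]{BMD26}, the values of $a$ on $\Gamma_{E'/F}$ sum to zero. Writing $\delta_1$ for the indicator function of $\Gamma_{E'}$, we conclude that $a = \sum_{\gamma \in \Gamma_{E'/F}} (\gamma-1)(a(\gamma)\delta_1)$.
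\end{proof}

\subsection{Necessity of the Kaletha gerbe}
In this subsection $F=\Q_p$. The next lemma supplies the abelian varieties that take the place of Serre's elliptic curve.

\begin{lem}\label{lem:serre}
Let $E/\Q_p$ be a finite extension and $n \geq 3$. There is a CM field $K$ with a place $v$ such that $K_v \cong E$, and an abelian variety $A$ over $\ov{\Q}_p$ with good reduction $A_0$, such that
\begin{itemize}
\item $\End^0(A) = K$, and $H^1(A)$ has rank $n$ over $K$;
\item $\End^0_K(A_0) \otimes_K K_v$ is a central division algebra of index $n$ over $E$.
\end{itemize}
\end{lem}

\begin{proof}
Choose totally real fields $K^+ \subset K'^+$, of relative degree $n$, such that $K^+ \otimes \Q_p \cong E$ and $K'^+ \otimes \Q_p$ is a field. With $K_0$ as above, put $K = K^+K_0$ and $K' = K'^+K_0$. Then $K$ has two places $v,\ov{v}$ above $p$, and each has a unique extension to $K'$. Choose a CM type of $K'$ containing exactly one embedding above $v$. Let $A'$ be an abelian variety of this type and $A_0$ its reduction.

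By the Shimura--Taniyama formula \cite{Tat71}, the $v$-part of $H^1_{\cris}(A_0)$ corresponds to the simple $E$-isocrystal of rank $n$ and slope $1/n$. Let $\pi \in K'$ be a Frobenius endomorphism of $A_0$. The elements $\pi^n$ and $N_{K'/K}(\pi)$ have the same absolute value at every place of $K'$, so a power of $\pi$ lies in $K$. By Tate's theorem, $\End^0_K(A_0)$ is then central simple of degree $n$ over $K$. Its completion at $v$ embeds in the endomorphism algebra of the simple isocrystal, and equals it by dimension.

The signature of $A'$ with respect to $K$ has an entry equal to $1$, so the discussion in \S\ref{sec:simple} applies. Consider the moduli scheme over $\Z_p$ of polarized abelian varieties with an action of a suitable order of $K$ and a level structure. For some finite extension $E_1/\Q_p$, the variety $A'$ defines an $\mc{O}_{E_1}$-point of it. The points with the same reduction form a neighborhood of $A'$ in the $p$-adic manifold of $E_1$-points of the generic fiber. Each proper closed subvariety is nowhere dense in this manifold. By Baire's theorem the neighborhood contains a generic $A$.
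\end{proof}

\begin{proof}[Proof of the converse in Theorem \ref{thm:rig}]
Let $H \colon \Mot \to \mc{T}$ satisfy (3) and (4), and let $\mc{G}$ be the gerbe of fiber functors of $\mc{T}$. Every finitely generated Tannakian subcategory of $\RigIsoc_{\Q_p}$ lies in some $R\mc{I}_{E/\Q_p,n}$ with $n \geq 3$. Take $A$ as in Lemma \ref{lem:serre} and let $\Delta$ be the division algebra obtained there.

The $v$-part of $H^1(A)$ is an object of $\mc{T}$ with an action of $E$, that is, a vector bundle $W$ on $\mc{G}_E$. It has rank $n$, because tensor functors preserve the traces of elements of $K$. By (4), the algebra $\Delta^{\mathrm{op}}$ acts on $W$. The map $\Delta^{\mathrm{op}} \otimes_E \mc{O} \to \mc{E}nd(W)$ is a homomorphism between Azumaya algebras of the same rank, so it is an isomorphism. The motive $\bigwedge^n_K h^1(A)$ has rank one over $K$, so its group is a torus, and (3) shows that $\det W$ is trivial.

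Thus the $\mathrm{PGL}_n$-torsor defined by $\Delta^{\mathrm{op}}$ lifts to $\mathrm{SL}_n$ over $\mc{G}_E$. In other words, $\mc{G}_E$ maps to the $\mu_n$-gerbe of such lifts. The class of that gerbe generates $H^2(E,\mu_n) = \mathrm{Br}(E)[n]$, so $\mc{G}_E$ maps to every $\mu_n$-gerbe over $E$. By Shapiro's lemma, the gerbe of $R\mc{I}_{E/\Q_p,n}$ is the Weil restriction of a $\mu_n$-gerbe over $E$. It therefore receives a morphism from $\mc{G}$, which is a tensor functor $R\mc{I}_{E/\Q_p,n} \to \mc{T}$.
\end{proof}

In particular, no theory satisfying (3) and (4) takes values in $\Isoc_{\Q_p}$. Indeed, the isocrystal gerbe has connected band, so any gerbe with finite band that it maps to is neutral.

\subsection{Comparison with Frobenius}
Let $X$ have good reduction and put $G_X = G_{h(X)}$. Choose a finite extension $K/\Q_p$, with residue field $\F_q$, over whose integers $X$ has a smooth projective model. When $K$ is large enough, the geometric Frobenius acts through $G_X(\Q_\ell)$ for all $\ell \neq p$, and the crystalline $q$-Frobenius is an automorphism of $b_p(G_X)$. Write $\gamma_v$ for the semisimple parts of these elements. Enlarging $K$ replaces them by a common power.

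\begin{defn}\label{def:compatible}
The variety $X$ is \emph{Frobenius compatible} if, for some such $K$, the elements $\gamma_v$ for all finite $v$ define one and the same point of $(G_X \git G_X)(\Q)$.
\end{defn}

The following argument is that of Katz and Messing \cite{KM74}.

\begin{lem}\label{lem:hodge}
If the powers of $X$ satisfy the Hodge conjecture, then $X$ is Frobenius compatible.
\end{lem}

\begin{proof}
By Poincar\'e duality, every irreducible representation of $G_X$ occurs in some $H^i(X^n)(r)$. So the coordinate ring of $G_X \git G_X$ is generated by finitely many functions of the form
\begin{equation*}
g \mapsto \mathrm{tr}\big(g \circ e \mid H^i(X^n)(r)\big),
\end{equation*}
where $e$ is a $G_X$-equivariant endomorphism of $H^i(X^n)$. Such an $e$ is a Hodge class, so it is the class of an algebraic cycle, which we may assume is defined over $K$. By the Lefschetz trace formula, the value of the function at $\gamma_v$ is $(-1)^i q^{-r}$ times the intersection number of the specialization of this cycle with the transposed graph of Frobenius. This number is rational and independent of $v$.
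\end{proof}

We next recall the object that should be attached to the special fiber. An object of $\Kt_\Q$ is determined up to isomorphism by the multiset of characters of the band that occur in it. A character is determined by its local components, namely its slope at each finite place of $\ov{\Q}$ and its degree at each infinite place. For a Weil $q$-number $\alpha$ of weight $i$, let $\delta(\alpha)$ be the character with slope $x(\alpha)/x(q)$ at each place $x \mid p$, slope $0$ at the other finite places, and degree $i$ at the infinite places (cf.\ \cite{LR87}). It is unchanged when $(\alpha,q)$ is replaced by $(\alpha^m,q^m)$. The following statement, together with Lemma \ref{lem:hodge}, is the precise form of Theorem \ref{thm:frob}.

\begin{thm}
The choices in \S\ref{sec:HKt} can be made so that the following holds for every Frobenius compatible $X$. If $M$ is a motive of weight $i$ in the Tannakian subcategory generated by $X$, then the characters of $H_{\Kt}(M)$ are the $\delta(\alpha)$, where $\alpha$ runs with multiplicity through the Frobenius eigenvalues of $M$.
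\end{thm}

\begin{proof}
Suppose that $H_j$ is a quotient of $G_X$ for some Frobenius compatible $X$. The images of the $\gamma_v$ in $H_j$ satisfy the hypotheses of Proposition \ref{prop:adjoint}(2). Indeed, their adjoint eigenvalues are ratios of Weil numbers of equal weight. Also, the slopes of an isocrystal over $\F_q$ are the normalized valuations of its Frobenius eigenvalues, so the Newton point of $b_p(H_j)$ factors through the Zariski closure of $\gamma_p^{\Z}$. For such $j$ we use Proposition \ref{prop:adjoint}(2) in the proof of Lemma \ref{lem:factor}. Up to common powers, the images of the $\gamma_v$ depend only on $H_j$ and not on $X$, since they come from the Galois representations of \S\ref{sec:mot}. So one choice serves for all $X$. For the remaining $j$ we make any choice.

Now fix a Frobenius compatible $X$, put $G=G_X$, and let $b \in B(\Q,G)$ be the class defining $H_{\Kt}$. After enlarging $K$, the pushout of $b$ to each simple factor of $G^{\ad}$ has an automorphism which localizes at $p$ to the image of $\gamma_p$. The image of $\gamma_p$ in $G^{\ab}$ is rational by assumption. Together these elements form an automorphism $\gamma'$ of the pushout of $b$ to $G^{\ad} \times G^{\ab}$. Let $m$ kill the kernel of $G \to G^{\ad} \times G^{\ab}$. The $m$th power of a lift of $\gamma'$ does not depend on the lift, so it is an element $\gamma \in J_b(\Q)$. It is geometrically conjugate to $\gamma_p^m$. Hence $\gamma$ acts semisimply on $H_{\Kt}(M)$, with eigenvalues the $\alpha^m$.

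Consider two rational cocharacters of $G$ over $\ov{\Q}_p$: the Newton point of $b$ at $p$, and the one given by the valuations of the eigenvalues of $\gamma$, normalized so that $q^m$ has valuation $1$. The corresponding cocharacters for the pair $(b_p(G),\gamma_p^m)$ are equal. That pair and the localization of $(b,\gamma)$ have isomorphic pushouts to $G^{\ad} \times G^{\ab}$. So our two cocharacters agree in $G^{\ad} \times G^{\ab}$, and hence in $G$.

Finally, decompose $H_{\Kt}(M)$ over $\ov{\Q}$ into joint eigenspaces for $\gamma$ and the band. Suppose that the eigenvalue $\alpha^m$ occurs together with the character $\delta$. By the previous paragraph, $\delta$ and $\delta(\alpha)$ agree at the chosen place of $\ov{\Q}$ above $p$. By Theorem \ref{thm:kt}, they agree at the chosen places above $\infty$ and above each $\ell \neq p$. The set of pairs $(\alpha^m,\delta)$ that occur is stable under $\Gamma_\Q$, so the two characters agree at every place of $\ov{\Q}$. Therefore $\delta = \delta(\alpha)$.
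\end{proof}

\end{document}
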